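\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On endpoint Strichartz estimates on waveguides with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint Strichartz estimate for the Schr\"odinger equation, globally in time and without loss of derivatives, on every waveguide $\R^m\times\T^n$ with $m,n\ge1$. This answers questions of Barron--Christ--Pausader and of Deng--Fan--Yang--Zhao--Zheng. As an application, the mass-critical NLS on these waveguides is locally well-posed in $L^2$, and globally well-posed for small data.
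\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of main results}
Let $m,n\ge1$, $d=m+n$ and $X=\R^m\times\T^n$, where $\T^n$ is any flat torus, rational or not. We consider the solution $u=e^{it\Delta}f$ of
\[
iu_t+\Delta u=0,\qquad u(0)=f\in L^2(X),
\]
and measure it in the norm
\[
\|u\|_{\ell^qL^p}=\Big(\sum_{k\in\mathbb Z}\|u\|_{L^p(X\times[k,k+1])}^q\Big)^{1/q}.
\]

\begin{thm}\label{thm:main}
Let $p=\frac{2(d+2)}d$ and $q=\frac{2(d+2)}m$. Then
\begin{equation}\label{eq:main}
\|e^{it\Delta}f\|_{\ell^qL^p}\le C_X\|f\|_{L^2(X)}.
\end{equation}
In particular, $\|e^{it\Delta}f\|_{L^{2(d+2)/d}(X\times[0,1])}\le C_X\|f\|_{L^2(X)}$.
\end{thm}

\begin{rem}
The problem of the $L^{2(d+2)/d}$ estimate on waveguides of dimension $d\ge3$ is raised by Deng, Fan, Yang, Zhao and Zheng in \cite[Section 1.2.2]{DFYZZ}. The global form \eqref{eq:main} is Question 1 of Barron, Christ and Pausader \cite{BCP}, who proved the case $m=n=1$.
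\end{rem}

\begin{rem}
One cannot increase $p$ or decrease $q$, and the hypothesis $m\ge1$ cannot be dropped. See Appendix \ref{app}.
\end{rem}

Theorem \ref{thm:main} applies to the mass-critical equation
\begin{equation}\label{eq:nls}
iu_t+\Delta u=\pm|u|^{4/d}u,\qquad u(0)=f\in L^2(X).
\end{equation}

\begin{thm}\label{thm:nls}
Equation \eqref{eq:nls} is locally well-posed in $L^2(X)$, with solutions in $C_tL^2_x\cap L^{2(d+2)/d}_{x,t}$. If $\|f\|_{L^2}$ is small enough, the solution is global.
\end{thm}

\subsection{Background and motivations}
\subsubsection{Strichartz estimates on tori and waveguides}
On $\T^d$, data of frequency $N$ satisfy the $L^{2(d+2)/d}$ estimate with a loss $N^\epsilon$, by Bourgain \cite{B} and Bourgain--Demeter \cite{BD}. The sharp loss on the square torus is known to be logarithmic for $d=2$ \cite{HK} and for $d=1$ \cite{DFGGL,LY}.

Takaoka and Tzvetkov \cite{TT} found that there is no loss on $\R\times\T$, and \cite{BCP} made their estimate global. Both proofs use that $p=4$ is an even integer. For general $m,n$, Barron \cite{Ba} proved \eqref{eq:main} with a loss $N^\epsilon$, and removed the loss at larger exponents. Lossless endpoint estimates are also known on time intervals that shrink like a power of $N$; see Quinn \cite{Q} and, for $\R\times\T^2$, Cen--Zhang \cite{CZ}.

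\subsubsection{Decoupling}
Testing \eqref{eq:main} with $m=1$ on product data gives a lossless estimate on $\T^n$ at the exponent $2+\frac4{n+1}$. A proof must therefore remove the $N^\epsilon$ on the cross-section as well. For $\T^1$ the whole subcritical range was obtained in \cite{DFGGL}; see also \cite{Par} on decoupling for the parabola. We need a weighted decoupling inequality in every dimension, Theorem \ref{thm:dec}, and we prove it in full.

Several ideas come from earlier work. Our weights are a form of the refined decoupling of Guth--Iosevich--Ou--Wang \cite{GIOW}. The splitting of a square function into high and low frequencies is that of Guth--Maldague--Wang \cite{GMW}. Improving a hypothetical sharp exponent is the strategy of \cite{BD}, and the distinction between broad and narrow terms is due to Bourgain--Guth \cite{BG}. Lower-dimensional decoupling is used inside a bilinear estimate in \cite{Li,GLYZ}. Our partitions adapted to the mass are in the spirit of \cite{CDW,JW}, and we construct them by random sampling as in \cite{Cl}. Large values of a solution are treated by the kernel splitting of \cite{B,KV}.

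\subsubsection{Nonlinear problems on waveguides}
The norm $\ell^qL^p$ was introduced by Hani and Pausader \cite{HP} to study critical NLS on waveguides. At positive regularity one can often work away from the endpoint. For \eqref{eq:nls} the contraction argument allows no loss of derivatives. The case $d=2$ of Theorem \ref{thm:nls} is in \cite{TT}.

\subsection{Structure of the article}
Section \ref{s:pre} states the weighted decoupling theorem and derives two consequences. Section \ref{s:main} proves Theorem \ref{thm:main} from them. Section \ref{s:dec}, which does not use Section \ref{s:main}, proves the decoupling theorem. Section \ref{s:nls} proves Theorem \ref{thm:nls}, and the appendix discusses sharpness.

\subsection{Notations}
We write $z=(x,t)$ with $x=(x_1,\dots,x_d)$. Functions on $X$ are regarded as functions on $\R^d$ that are periodic in the last $n$ variables. The \emph{spectrum} of a function is its Fourier support with respect to $e^{i(x\cdot\xi-t\sigma)}$. Cubes in frequency space are dyadic; $\theta$ has center $\xi_\theta$ and side $\ell_\theta$, and $k\theta$ is its concentric dilate. The positive constants $c,C$, and those implicit in $\lesssim$ and $\sim$, depend only on $X$, the dimension and the fixed exponents. In Sections \ref{s:pre} and \ref{s:dec}, $p=2+2s$ is a variable exponent.

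\section{Preliminary}\label{s:pre}
\subsection{Boxes and weights}
For a cube $\theta\subset\R^d$ put
\[
\Box_k(\theta)=\{(\xi,\sigma):\xi\in k\theta,\ |\sigma-|\xi|^2|\le k\ell_\theta^2\},\qquad
|z|_\theta=\ell_\theta|x-2t\xi_\theta|_\infty+\ell_\theta^2|t|.
\]
If $\theta\subsetneq\tau$, then
\begin{equation}\label{eq:nest}
\Box_4(\theta)\subset\Box_3(\tau),\qquad |z|_\theta\le(\ell_\theta/\ell_\tau)|z|_\tau.
\end{equation}
All our definitions are invariant under the parabolic rescaling that maps a given cube to $[0,1]^d$.

A positive function $w$ is \emph{moderate} for a seminorm $|\cdot|$ if $w(z+z')\le C(1+|z'|)^Cw(z)$. Fix any $M\ge10d$. We call $w$ a \emph{$\theta$-weight} if
\[
w(z+z')\le(1+|z'|_\theta)^Mw(z).
\]
This class contains the constants and is closed under sums, minima, geometric means and averages of translates. By \eqref{eq:nest}, a $\theta$-weight is a $\tau$-weight for $\tau\supset\theta$. A function that is moderate for $|\cdot|_\theta$ is comparable to a $\theta$-weight when $M$ is large.

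Let $\omega_\theta$ be the multiple of $(1+|z|_\theta)^{-M}$ with integral one. Let $P_\theta$ be a smooth multiplier, obtained by rescaling a fixed one, that equals $1$ on $\Box_3(\theta)$ and is supported in $\Box_4(\theta)$. We use the following standard consequences of the rapid decay of kernels without comment.
\begin{itemize}
\item If $w$ is moderate for $|\cdot|_\theta$, then $P_\theta$ is bounded on $L^r(w)$, and $|h|^2\le w$ implies $|P_\theta h|^2\lesssim w$.
\item For $r\ge1$ we have $|P_\theta h|^r\lesssim|h|^r*\omega_\theta$, and the right side is a $\theta$-weight unless $h=0$.
\item A function moderate for $\ell|x|$ is comparable to one with spatial spectrum in $\{|\xi|\le\ell\}$. Hence functions with spatial spectra in distinct cubes of side $\ell$, or in bounded dilates of them, are almost orthogonal with respect to it.
\end{itemize}

\subsection{Weighted decoupling}
A \emph{family} $\Theta$ is a finite set of disjoint cubes, each with a \emph{mass} $a_\theta>0$. Given functions $f_\theta$ and $\theta$-weights $w_\theta$, let $f_\tau,w_\tau,a_\tau$ be the sums over $\theta\subset\tau$. We use the same notation for subfamilies, and write $f,w,a$ for the sums over $\Theta$. Let $s>0$, $0<\vartheta<1$, and put
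\[
p=2+2s,\qquad\gamma=\vartheta s,\qquad v_\tau=w_\tau^\vartheta a_\tau^{1-\vartheta},\qquad v=w^\vartheta a^{1-\vartheta}.
\]
H\"older's inequality gives $\sum v_\theta\le v$ and, for $g_\theta\ge0$,
\begin{equation}\label{eq:holder}
\Big(\sum g_\theta\Big)^{1+s}v^{-s}\le\sum g_\theta^{1+s}v_\theta^{-s}.
\end{equation}
Let $D(\Theta)=D_{s,\vartheta}(\Theta)$ be the least constant such that
\begin{equation}\label{eq:D}
\int_{\R^{d+1}}|f|^pv^{-s}\le D(\Theta)\sum_{\theta\in\Theta}\int_{\R^{d+1}}|f_\theta|^pv_\theta^{-s}
\end{equation}
for all $\theta$-weights $w_\theta$ and all Schwartz functions $f_\theta$ with spectrum in $\Box_3(\theta)$. Define $D^*(\Theta)$ in the same way with $\Box_4(\theta)$. The choice $w_\theta=a_\theta$ will be called \emph{constant weights}.

\begin{thm}\label{thm:dec}
Let $d\ge1$, $0<s<2/d$ and $0<\vartheta<1$. If the cubes of $\Theta$ all have the same side, then $D_{s,\vartheta}(\Theta)\le C(d,s,\vartheta,M)$.
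\end{thm}

Two properties follow from the definition. If $\Theta$ is the disjoint union of $\Theta_1,\dots,\Theta_L$, then
\begin{equation}\label{eq:split}
D(\Theta)\le L^{p-1}\max_l\,(a_{\Theta_l}/a)^{s-\gamma}D(\Theta_l).
\end{equation}
If $\cT$ is a coarser family, with masses $a_\tau$, and $\Theta|_\tau=\{\theta\in\Theta:\theta\subset\tau\}$, then
\begin{equation}\label{eq:comp}
D(\Theta)\le D(\cT)\max_{\tau\in\cT}D(\Theta|_\tau).
\end{equation}

We can also interpolate in $s$. The map $(h_\theta)\mapsto v^{-1/2}\sum P_\theta(v_\theta^{1/2}h_\theta)$ acts between the $L^p$ spaces of the measures $v_\theta\,dz$ and $v\,dz$, which do not depend on $s$. The $p$-th power of its norm, maximized over the weights, lies between $D$ and $CD^*$. So the Riesz--Thorin theorem applies.

For cubes of equal side, Theorem \ref{thm:dec} also bounds $D^*$: split into $2^d$ subfamilies and pass to dyadic parents. Interpolating with the trivial bound $(\#\Theta)^{p-1}$ at a larger exponent, we get
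\begin{equation}\label{eq:crit}
D_{2/d,\vartheta}(\Theta)\lesssim_\epsilon(\#\Theta)^\epsilon\qquad\text{for cubes of equal side.}
\end{equation}

Finally, \eqref{eq:D} transfers to $X\times\R$ when the weights and functions are periodic and the $f_\theta$ are bounded with spectrum in $\Box_2(\theta)$. To see this, multiply $f_\theta$ by a band-limited Schwartz cutoff, and let its scale tend to infinity, first in the periodic variables and then in the others.

\subsection{Whitney cubes of a hyperplane}
Put $K_0=100d^2$. Let $Z$ be a finite union of affine hyperplanes and let $\delta$ be dyadic. We denote by $\cW(Z,\delta)$ the set of maximal cubes $\theta$ with $\ell_\theta\ge\delta$ for which either $\ell_\theta=\delta$ or $\dist(\theta,Z)\ge K_0\ell_\theta$. These cubes partition $\R^d$ and satisfy $\dist(\theta,Z)\le3K_0\ell_\theta$.

A hyperplane $H$ \emph{crosses} $\theta$ if $\dist(\xi_\theta,H)\le9d\ell_\theta$. It then crosses every cube containing $\theta$. The cubes of side $\delta$ crossed by $H$ belong to $\cW(H,\delta)$.

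\begin{lem}\label{lem:LP}
Let $s>0$. Let $f_j$ be finitely many Schwartz functions on $\R$ with spectra in $\{|\xi|\sim2^j\}$, and let $v_j$ be uniformly moderate for $2^j|x|$. Then
\[
\int\Big|\sum f_j\Big|^p\Big(\sum v_j\Big)^{-s}\lesssim\sum\int|f_j|^pv_j^{-s}.
\]
\end{lem}
\begin{proof}
Put $V=\sum v_j$ and $V_j=\sum_{i\le j}v_i$. For a dyadic interval $I$ of length $2^{-j}$, let $v_I,V_I$ be the values of $v_j,V_j$ at its center. Apply a smooth partition of unity to the primitive of $f_j$ and differentiate. This gives $f_j=\sum_{|I|=2^{-j}}c_I\psi_I$, where $\psi_I$ has mean zero, is supported in $2I$, satisfies $|\psi_I|+|I||\psi_I'|\le1$, and
\[
\sum_{|I|=2^{-j}}|c_I|^pv_I^{-s}|I|\lesssim\int|f_j|^pv_j^{-s}.
\]
On $\{V\sim\lambda\}$ only intervals with $V_I\le C\lambda$ contribute. Since $v_jV_j^{-1/2}\le2(V_j^{1/2}-V_{j-1}^{1/2})$, these intervals satisfy $\sum v_I(\lambda/V_I)^{1/2}\one_I\lesssim\lambda$. The Littlewood--Paley bound $\|\sum c_I\psi_I\|_p\lesssim\|(\sum|c_I|^2\one_I)^{1/2}\|_p$ and H\"older's inequality now give
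\[
\int_{V\sim\lambda}\Big|\sum f_j\Big|^pV^{-s}\lesssim\sum_{V_I\le C\lambda}|c_I|^pv_I^{-s}(V_I/\lambda)^{s/2}|I|.
\]
Sum over dyadic $\lambda$.
\end{proof}

\begin{lem}\label{lem:flat}
Assume Theorem \ref{thm:dec} in dimension $d-1$ and let $0<s<2/(d-1)$; if $d=1$, assume only $s>0$. If $Z$ is a union of $O(1)$ hyperplanes, then $D^*_{s,\vartheta}(\Theta)\lesssim1$ for every family $\Theta\subset\cW(Z,\delta)$.
\end{lem}
\begin{proof}
After splitting $\Theta$, we may assume that one hyperplane $H$ is nearest to all its cubes. After a rotation and a Galilean transformation, $H=\{\xi_d=0\}$.

The cubes of a given side $\ell$ lie within $O(\ell)$ of $H$. If $d=1$ there are $O(1)$ of them. If $d\ge2$, fix $x_d$. As a function of the other variables, $f_\theta$ then has spectrum in $\Box_3(\theta')$ for a cube $\theta'\subset\R^{d-1}$ of side $C\ell$. The map $\theta\mapsto\theta'$ is $O(1)$-to-one, and $w_\theta$ is moderate for $|\cdot|_{\theta'}$. Theorem \ref{thm:dec} in dimension $d-1$, integrated in $x_d$, proves \eqref{eq:D} for the cubes of side $\ell$.

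For $\ell>\delta$, the sum over the cubes of side $\ell$ has spectrum in $\{|\xi_d|\sim\ell\}$. Lemma \ref{lem:LP} in the variable $x_d$ combines the different sides.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:main}
In this section $s=2/d$, and $p,q$ are as in Theorem \ref{thm:main}. Note that $2<p<q$ and $\frac2q+\frac mp=\frac m2$, so $(q,p)$ is a non-endpoint admissible pair on $\R^m$. The $\ell^qL^p$ norm is at most the $L^q_tL^p_x$ norm, and at most the global $L^p$ norm. In particular, \eqref{eq:main} holds for data with boundedly many torus modes.

Fix a Schwartz function $\varphi(t)$ with spectrum in $[-1,1]$ and $|\varphi|\ge1$ on $[0,1]$. Put $[u]_k=\|\varphi(t-k)u\|_{L^p(X\times\R)}$. Then $\|[u]_k\|_{\ell^q}\sim\|u\|_{\ell^qL^p}$.

\subsection{Geometric heuristic}
The frequency $\xi_1$ is a continuous variable, so some hyperplane $\{\xi_1=\text{const}\}$ cuts the data into halves of equal mass. Where one half of the solution dominates, we gain the factor $2^{1/p-1/2}<1$. What remains is the region where both halves are large.

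We split each half along the Whitney cubes of the hyperplane. This is a decoupling problem in dimension $d-1$, where $p$ is subcritical, so it costs only a constant. Waves from cubes on opposite sides have different velocities in the unbounded direction $x_1$. They can therefore be concentrated at the same place only for a short time, and on that time scale the Euclidean dispersive estimate is available.

\subsection{A refined Euclidean estimate}
\begin{lem}\label{lem:euc}
Let $u$ be a linear solution on $\R^m$ with $\|u(0)\|_2\le1$ and frequencies $|\xi|\lesssim1$. For measurable $0\le\chi\le1$ put
\[
\Lambda=\sup_{I,\Sigma}\frac1{|I|}\int_I\int_\Sigma|u|^2\chi\,dx\,dt,
\]
where $I$ is an interval with $|I|\ge1$ and $\Sigma=\{x_1\in J\}$ is a slab with $|J|=|I|$. For each $\alpha>0$ there is $c>0$ such that $\|u\chi^\alpha\|_{L^q_tL^p_x}\lesssim\Lambda^c$.
\end{lem}
\begin{proof}
Let $b(t)=\|u\chi^\alpha\|_{L^p_x}$ and $F=b^{q-p}|u|^{p-2}u\chi^{\alpha p}$. Then $\|b\|_q^q=\langle u,F\rangle$. By the Euclidean Strichartz estimate \cite{KT}, $\psi(t)=\|F(t)\|_{p'}\le b(t)^{q-1}$ satisfies $\|\psi\|_{q'}\lesssim1$.

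Suppose that $1+|t-t'|\sim T$ and that $\Sigma,\Sigma'$ are slabs of width $T$. The frequency-localized propagator from time $t'$ to time $t$ has kernel $O_A(T^{-m/2}(1+|x|/T)^{-A})$ for every $A$. By interpolation with $L^2$, it maps $L^{p'}(\Sigma')$ to $L^p(\Sigma)$ with norm $\lesssim T^{-2/q}(1+\dist(\Sigma,\Sigma')/T)^{-2}$. The $TT^*$ argument therefore gives
\[
\|b\|_q^{2q}\lesssim\sum_{I,\Sigma}\phi_{I,\Sigma}^2,\qquad\phi_{I,\Sigma}=|I|^{-1/q}\int_I\|F(t)\|_{L^{p'}(\Sigma)}\,dt,
\]
where $I$ and $\Sigma$ are dyadic. Use Minkowski's inequality, and then group the intervals by the size $2^i$ of the average of $\psi$ (compare \cite{BV}). Since $p'>q'$,
\[
\sum_{I,\Sigma}\phi_{I,\Sigma}^{p'}\le\sum_I\Big(|I|^{-1/q}\int_I\psi\Big)^{p'}\lesssim\sum_i\big(2^{iq'}|\{\mathcal M\psi\gtrsim2^i\}|\big)^{p'/q'}\lesssim1,
\]
where $\mathcal M$ is the maximal function. As $p'<2$, it remains to show $\phi_{I,\Sigma}\lesssim\Lambda^c$.

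Choose a small $\beta\in(0,2\alpha)$ and the admissible pair $(q_1,p_1)$ with $\frac1p=\frac\beta2+\frac{1-\beta}{p_1}$ and $\frac1q=\frac{1-\beta}{q_1}$. With $y(t)=\int_\Sigma|u|^2\chi\,dx\le1$ we have
\[
\|F(t)\|_{L^{p'}(\Sigma)}\le b^{q-p}\big(y^{\beta/2}\|u(t)\|_{p_1}^{1-\beta}\big)^{p-1}.
\]
Both $b$ and $\|u(t)\|_{p_1}^{1-\beta}$ are bounded in $L^q_t$. H\"older's inequality in time gives $\phi_{I,\Sigma}^q\lesssim|I|^{-1}\int_Iy^{\beta q(p-1)/2}\lesssim\Lambda^c$.
\end{proof}

\subsection{Interaction of two cubes}
Let $H=\{\xi_1=0\}$.

\begin{prop}\label{prop:two}
Let $Q,Q'\in\cW(H,1)$ lie on opposite sides of $H$. Let $u,u'$ be linear solutions on $X$ of $L^2$ norm one, with frequencies in $Q$ and $Q'$. Then
\[
\|\min(|u|,|u'|)\|_{\ell^qL^p}\lesssim1.
\]
\end{prop}
\begin{proof}
Let $L=\max(\ell_Q,\ell_{Q'})$. We may assume that $L$ is large, since otherwise there are $O(1)$ torus modes. For $\xi\in Q$ and $\xi'\in Q'$ we then have $|\xi_1|,|\xi_1'|\lesssim L\lesssim|\xi_1-\xi_1'|$. We take $\vartheta=1/2$.

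For dyadic $1\le K\le L$, write $u=\sum a_\theta^{1/2}u_\theta$, where $u_\theta$ has norm one and frequencies in a cube $\theta$ of side $K$. Thus $\sum a_\theta=1$. Let $\varrho_\theta(x_1,t)$ be the integral of $|u_\theta|^2$ in $x_2,\dots,x_d$. Primes denote the same objects for $u'$. Plancherel's theorem in $x_2,\dots,x_d$ and the one-dimensional bilinear $L^2$ estimate give
\begin{equation}\label{eq:1d}
\iint\varrho_\theta\varrho'_{\theta'}\,dx_1dt\lesssim L^{-1}.
\end{equation}
This remains true if either factor is translated in $(x_1,t)$. Let $\nu_0=L^{-\delta_0}$, with $\delta_0\in(0,\frac12)$ to be chosen.

\emph{Step 1: all but a few unit intervals.} Take $K=1$ and put
\[
\mu_\theta=\varrho_\theta*(1+|x_1|/L+|t|)^{-10},\qquad\mu=\sum a_\theta\mu_\theta,\qquad\mu_*=\min(\mu,\mu',\nu_0).
\]
These functions are moderate for $|x_1|/L+|t|$, and hence for each $|\cdot|_\theta$. Tile the $(x_1,t)$ plane by $L\times1$ rectangles $R$, and let $\mu(R)$ be the value of $\mu$ at the center of $R$. By \eqref{eq:1d}, $\sum_R\mu(R)\mu'(R)\lesssim1$. So there is a union $\cB_0$ of $O(\nu_0^{-2})$ unit time intervals outside which $\mu_*$ equals $\mu$ or $\mu'$ at every point.

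Let $\chi_\theta=\mu_*/(\mu_*+\mu_\theta)$. Apply \eqref{eq:crit} with the weights $w_\theta=a_\theta/\chi_\theta$, whose sum equals $2$ on $\{\mu_*=\mu\}$. We get
\[
[u\one_{\mu_*=\mu}]_k^p\lesssim L^\epsilon\sum_\theta a_\theta[u_\theta\chi_\theta^{\gamma/p}]_k^p.
\]
We apply Lemma \ref{lem:euc} to each of the $O(1)$ torus modes of $u_\theta$, in the frame moving with velocity $2\xi_\theta$. A region $\Sigma\times I$ with $|I|=T$ meets $O(T(1+T/L))$ rectangles. On each of them $\iint_R\varrho_\theta\chi_\theta\lesssim\mu_*(R)$. Since $\mu_*\le\nu_0$ and $\sum_R\mu_*(R)^2\lesssim1$,
\[
\Lambda\lesssim\sup_{T\ge1}\min\big((1+T/L)\nu_0,\ (T^{-1}+L^{-1})^{1/2}\big)\lesssim\nu_0.
\]
Use Minkowski's inequality in $\ell^{q/p}$, and argue in the same way for $u'$. This gives
\begin{equation}\label{eq:step1}
\|\min(|u|,|u'|)\one_{t\notin\cB_0}\|_{\ell^qL^p}\lesssim L^\epsilon\nu_0^c.
\end{equation}

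\emph{Step 2: shortening the exceptional intervals.} For general $K$ put
\[
w_\theta=a_\theta K^{d+2}\,\varrho_\theta*\big(1+K|x_1-2t\xi_{\theta,1}|+K^2|t|\big)^{-10}.
\]
Bernstein's inequality and $u_\theta=P_\theta u_\theta$ give $a_\theta|u_\theta|^2\lesssim w_\theta\lesssim a_\theta K^d$. Let $I$ be an interval of length $K^{-2}$, and apply \eqref{eq:crit} to $u$ multiplied by $\varphi$ rescaled to $I$. We obtain
\[
\int_{X\times I}|u|^pw^{-\gamma}\lesssim L^\epsilon K^{-2}K^{d(s-\gamma)}=L^\epsilon K^{-d\gamma}.
\]
So the part of $X\times I$ where $\min(w,w')\le\nu K^d$ contributes $O(L^\epsilon\nu^\gamma)$ to $\int\min(|u|,|u'|)^p$.

By \eqref{eq:1d}, $\iint ww'\lesssim K^{2d-2}L^{-1}$. Both $w$ and $w'$ vary by a bounded factor on rectangles of size $K^{-1}\times(KL)^{-1}$. Hence the times at which $\min(w,w')>\nu K^d$ for some $x_1$ are covered by $O(\nu^{-2})$ intervals of length $(KL)^{-1}$.

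For $i\ge1$ take $K=K_i\sim L^{1-2^{1-i}}$ and $\nu=\nu_i=\nu_{i-1}^{3/\gamma}$, and let $\cB_i$ be the union of these intervals. Note that $K_1=1$ and $(K_iL)^{-1}\sim K_{i+1}^{-2}$. Therefore
\begin{equation}\label{eq:step2}
\int_{X\times(\cB_{i-1}\setminus\cB_i)}\min(|u|,|u'|)^p\lesssim\nu_{i-1}^{-2}L^\epsilon\nu_i^\gamma\le L^\epsilon\nu_0.
\end{equation}

\emph{Step 3: large values.} After a Galilean transformation, $u$ has frequencies $O(L)$. Let $\mathcal K$ be the kernel of the propagator with a smooth cutoff to such frequencies. Its Euclidean factor is $O(|t|^{-m/2})$. Its periodic factor is $O(L^n)$, and is $O(|t|^{-n/2})$ for $|t|\le1/L$ by Poisson summation. Thus convolution with $\mathcal K\one_{|t|\le1/L}$ maps $L^{p'}$ to $L^p$, by the usual Hardy--Littlewood--Sobolev argument, while $|\mathcal K|\lesssim L^{d-1/2}$ for $|t|>1/L$.

Let $B=\int_{|u|>\lambda}|u|^p$, the integral being over any bounded time interval. The $TT^*$ argument with the function $|u|^{p-2}u\one_{|u|>\lambda}$ gives
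\[
B^2\lesssim B^{2/p'}+L^{d-1/2}\lambda^{-2}B^2.
\]
So $B\lesssim1$ for $\lambda=CL^{d/2-1/4}$. Using conservation of mass where $|u|\le\lambda$, we get
\begin{equation}\label{eq:step3}
\int_{X\times\cB_j}|u|^p\lesssim1+\lambda^{p-2}|\cB_j|\lesssim1+\nu_j^{-2}L^{2^{1-j}-1/d}.
\end{equation}
Fix $j$ with $2^{1-j}<\frac1{2d}$. Then choose $\delta_0$ so that $\nu_j^{-2}\le L^{1/(2d)}$, and finally choose $\epsilon$ small. The proposition follows from \eqref{eq:step1}, \eqref{eq:step2} for $i\le j$, and \eqref{eq:step3}.
\end{proof}

\subsection{Proof of estimate \eqref{eq:main}}
Let $A$ be the best constant in $\|[u]_k\|_{\ell^q}\le A\|u(0)\|_2$ for data whose frequency support has diameter at most $N$. It is finite, and we must bound it independently of $N$.

Let $\|u(0)\|_2=1$. After a Galilean transformation in $x_1$, we have $u=2^{-1/2}(u_++u_-)$, where $u_\pm$ has norm one and frequencies in $\{\pm\xi_1>0\}$. Now
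\[
|u_++u_-|\le(|u_+|^p+|u_-|^p)^{1/p}+\min(|u_+|,|u_-|).
\]
Since $q\ge p$, it follows that
\begin{equation}\label{eq:half}
\|[u]_k\|_{\ell^q}\le2^{\frac1p-\frac12}A+\big\|[\min(|u_+|,|u_-|)]_k\big\|_{\ell^q}.
\end{equation}
It suffices to bound the last term by $CA^{1-c}$.

Write $u_\pm=\sum_{Q\in\Theta_\pm}a_Q^{1/2}u_Q$, where $\Theta_\pm\subset\cW(H,1)$ and each $u_Q$ has norm one. Fix $k$ and put
\[
U_\pm=\varphi(t-k)u_\pm,\quad U_Q=\varphi(t-k)u_Q,\quad h_Q=(|U_Q|^{p/2}*\omega_Q)^{4/p},\quad g_\pm=\sum_{\Theta_\pm}a_Qh_Q,
\]
\[
\mathcal L_k=\sum_{\Theta_+\cup\Theta_-}a_Q[u_Q]_k^p,\qquad
\mathcal I_k=\sum_{Q\in\Theta_+,\,Q'\in\Theta_-}a_Qa_{Q'}\int(h_Qh_{Q'})^{p/4}.
\]
Then $|U_Q|^2\lesssim h_Q$ and $\int h_Q^{p/2}\le[u_Q]_k^p$. Choose $s<s_1<2/(d-1)$. Apply Lemma \ref{lem:flat} at the exponent $s_1$, with weights $a_Qh_Q$ and $\gamma=s_1-s$. It gives $\int|U_\pm|^{2+2s_1}g_\pm^{s-s_1}\lesssim\mathcal L_k$. Use this with H\"older's inequality on the set $\{g_\pm\le g_\mp\}$. With $\beta=\frac{s_1-s}{1+s_1}$, we obtain
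\[
[\min(|u_+|,|u_-|)]_k^p\lesssim\Big(\int(g_+g_-)^{p/4}\Big)^\beta\mathcal L_k^{1-\beta}.
\]
Since $0<s\le1$, H\"older's inequality also gives
\[
g_\pm^{p/4}\le\Big(\sum_{\Theta_\pm}a_Qh_Q^{p/4}\Big)^s\Big(\sum_{\Theta_\pm}a_Qh_Q^{p/2}\Big)^{(1-s)/2},
\qquad\text{so}\qquad\int(g_+g_-)^{p/4}\le\mathcal I_k^s\mathcal L_k^{1-s}.
\]

By Minkowski's inequality, $\|\mathcal L_k\|_{\ell^{q/p}}\le2A^p$. The sequence $\mathcal I_k$ is an average over $Q,Q',z,z'$ of the sequences $\int|U_Q(\cdot-z)U_{Q'}(\cdot-z')|^{p/2}$. Write the product of the two translated solutions as their minimum times their maximum. By Proposition \ref{prop:two} and the definition of $A$, each of these sequences has $\ell^{q/p}$ norm $O(A^{p/2})$.

The last term of \eqref{eq:half} is therefore $O(A^{1-s\beta/2})$. Taking the supremum over $u$ gives $A\lesssim1$. This proves Theorem \ref{thm:main}, given Theorem \ref{thm:dec}. \qed

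\section{Proof of Theorem \ref{thm:dec}}\label{s:dec}
We argue by induction on $d$, so Lemma \ref{lem:flat} is available. Iterating that lemma $N$ times costs $C^N$. The main work is to improve this to $e^{o(N)}$ when $s<2/d$. A high--low argument then gains a factor $e^{-cN}$, which removes the loss.

\subsection{Setting up}
Let $r_0=r_0(d)$ be the integer in Lemma \ref{lem:cut} below. A \emph{tree} is a finite collection of cubes, called nodes, grown from a root by the following rule, with a fixed dyadic $\delta$. A node $\tau$ is either a leaf, or has as children some cubes of $\cW(Z_\tau,\delta)$ strictly contained in $\tau$. Here $Z_\tau$ is a union of at most $r_0$ hyperplanes, which contains the faces of $\tau$ unless $\tau$ is the root. The leaves carry masses, and $D$ of the tree means $D$ of its family of leaves.

The \emph{depth} of a cube is the number of nodes strictly containing it. The \emph{height} of the tree is the largest depth of a leaf. A \emph{level} is a family covering the leaves, of one of two kinds:
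\begin{itemize}
\item a \emph{generation}, consisting of the nodes of a given depth;
\item a \emph{uniform level}, consisting of the cubes of a given side that contain leaves.
\end{itemize}
A level $\cT$ cuts the tree into an \emph{upper tree}, whose leaves are $\cT$, and \emph{lower trees}, rooted at the cubes of $\cT$. For a uniform level, the upper tree has the side of that level in place of $\delta$.

A family is \emph{separated} if $\dist(\theta,\theta')\ge10d\max(\ell_\theta,\ell_{\theta'})$ for distinct members. A uniform level splits into $O(1)$ separated families. So does a generation that contains no leaves. Indeed, suppose that two of its nodes satisfy $\ell_{\theta'}\le\ell_\theta$ and $\dist(\theta,\theta')<10d\ell_\theta$. The condition on faces forces them to be siblings, and then the Whitney property gives $\ell_{\theta'}\ge\ell_\theta/4$. Each node is therefore too close to only $O(1)$ others.

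By Lemma \ref{lem:flat} and \eqref{eq:nest}, a tree of height at most $N$ satisfies
\begin{equation}\label{eq:triv}
D^*_{s,\vartheta}\le C_{s,\vartheta}^N\qquad\big(0<s<\tfrac2{d-1},\ 0<\vartheta<1\big).
\end{equation}
Fix $\vartheta$. Let $D_s(N)$ be the supremum of $D_{s,\vartheta}$ over such trees, and put
\[
\eta(s)=\limsup_{N\to\infty}N^{-1}\log D_s(N)\ge0.
\]
Sorting the leaves by depth and applying Lemma \ref{lem:flat} to the last generation shows that $D^*\lesssim N^pD_s(N)$. Hence, uniformly for trees of height $N'\le N$,
\begin{equation}\label{eq:upper}
D^*_{s,\vartheta}\le e^{\eta(s)N'+o(N)}.
\end{equation}
By interpolation, $\eta/p$ is convex in $1/p$, so $\eta$ is convex in $s$.

\begin{prop}\label{prop:tree}
For every $0<\vartheta<1$ and $0<s<2/d$ we have $\eta(s)=0$.
\end{prop}

\subsection{Reduction to Proposition \ref{prop:tree}}
Let $\cR$ be a set of cubes of side $\ell$ in $[0,1]^d$. We write $\bar D(\cR)$ for the supremum of $D^*(\cR)$ over all choices of masses.

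\begin{lem}\label{lem:loc}
Let $f_\rho$ have spectrum in $\Box_3(\rho)$, $\rho\in\cR$. If $\Xi$ and $b_\rho$ are moderate for $\ell^2|z|$ and $\sum b_\rho\le1$, then
\[
\int\Big|\sum f_\rho\Big|^p\Xi\lesssim\bar D(\cR)\sum\int|f_\rho|^pb_\rho^{-s}\Xi.
\]
\end{lem}
\begin{proof}
Tile $\R^{d+1}$ by cubes $B$ of side $\ell^{-2}$. Multiply $f_\rho$ by a Schwartz bump adapted to $B$, with spectrum in a ball of radius $c\ell^2$. Apply \eqref{eq:D} with constant weights, taking as masses the values of $b_\rho$ at the center of $B$. Multiply by the value of $\Xi$ there, and sum over $B$.
\end{proof}

\begin{lem}\label{lem:HL}
Let $0<s<s_1<2/d$. Let $\Theta$ be a family of cubes of side $\delta$ in $[0,1]^d$, and let $\cT$ be a coarser family of cubes of side at most $\ell^2\le1$. Let $\cR$ be the cubes of side $\ell$ containing them. Suppose that for each hyperplane, the cubes of $\cT$ of side greater than $\delta$ that it crosses have total mass at most $\mu a$. Put
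\[
\beta=\frac{s_1-s}{1+s_1},\quad\vartheta_1=\frac{\gamma+s_1-s}{s_1},\quad D_1=\max_{\rho\in\cR}D_{s_1,\vartheta_1}(\cT|_\rho),\quad D_2=\max_{\tau\in\cT}D(\Theta|_\tau).
\]
Then
\[
D(\Theta)\lesssim\bar D(\cR)\,(1+\mu^cD_2)^\beta(D_1D_2)^{1-\beta}.
\]
\end{lem}
\begin{proof}
We may assume that $a=1$ and that no $f_\tau$ vanishes identically. Put
\[
\Phi_\Theta=\sum_\theta\int|f_\theta|^pv_\theta^{-s},\qquad\Phi_\cT=\sum_\tau\int|f_\tau|^pv_\tau^{-s}\le D_2\Phi_\Theta.
\]
Let $g_\tau=|f_\tau|^2*\omega_\tau$, and let $g_\rho$ and $g$ be the corresponding sums. Apply Lemma \ref{lem:loc} with $\Xi=v^{-s}$ and $b_\rho=(g_\rho/g)^\beta(v_\rho/v)^{1-\beta}$. The resulting integrand equals
\[
(g_\rho g^sv^{-s})^\beta\big(|f_\rho|^{2+2s_1}g_\rho^{s-s_1}v_\rho^{-s}\big)^{1-\beta}.
\]
For the second factor, use the definition of $D_1$ with the $\tau$-weights $(g_\tau^{s_1-s}w_\tau^\gamma)^{1/(s_1-s+\gamma)}$. As $|f_\tau|^2\lesssim g_\tau$, this gives
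\[
\sum_\rho\int|f_\rho|^{2+2s_1}g_\rho^{s-s_1}v_\rho^{-s}\lesssim D_1\Phi_\cT.
\]
By H\"older's inequality it remains to prove
\begin{equation}\label{eq:HL}
\int g^{1+s}v^{-s}\lesssim\Phi_\Theta+\mu^c\Phi_\cT.
\end{equation}

Since $M/(1+s)>d+1$, convolution with $\omega_\tau$ is bounded on $L^{1+s}(v_\tau^{-s})$, and on $L^{1+s}(v_\theta^{-s})$ for $\theta\subset\tau$. So by \eqref{eq:holder}, the cubes $\tau$ of side $\delta$ contribute $O(\Phi_\Theta)$.

Let $\ell_\tau>\delta$. Let $\psi$ be a smooth function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Only neighboring pairs of cubes contribute to $\psi(|D_x|/\delta)|f_\tau|^2$. Hence $|\psi(|D_x|/\delta)g_\tau|$ is at most a constant times the sum of the functions $|f_\theta|^2*\omega_\tau$, $\theta\subset\tau$, each averaged in $x$ at scale $1/\delta$. By \eqref{eq:holder}, these low parts also contribute $O(\Phi_\Theta)$.

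On the spectrum of $g_\tau$ we have $|\sigma-2\xi_\tau\cdot\xi|\le3\sqrt d\,\ell_\tau|\xi|+6\delta^2$. The rest of $g_\tau$ is therefore $\Pi_\tau g_\tau$, where $\Pi_\tau$ has symbol
\[
\big(1-\psi(|\xi|/\delta)\big)\,\psi\Big(\frac{\sigma-2\xi_\tau\cdot\xi}{9d\ell_\tau|\xi|}\Big).
\]
In the variables $\xi/\delta$ and $(\sigma-2\xi_\tau\cdot\xi)/(\delta\ell_\tau)$, this is a fixed smooth symbol of order zero. Its kernel is a Calder\'on--Zygmund kernel that decays rapidly for $(\delta/\ell_\tau)|z|_\tau\ge1$. By \eqref{eq:nest}, $w_\tau$ is moderate for $(\delta/\ell_\tau)|z|_\tau$. So $\Pi_\tau$ is uniformly bounded on $L^r$ for $1<r<\infty$, and on $L^{1+s}(w_\tau^{-s})$. H\"older's inequality gives
\[
\int\Big|\sum\Pi_\tau h_\tau\Big|^{1+s}w^{-s}\lesssim\sum\int|h_\tau|^{1+s}w_\tau^{-s},\qquad
\int\Big|\sum\Pi_\tau h_\tau\Big|^r\lesssim\sum a_\tau^{1-r}\int|h_\tau|^r.
\]
If the symbol of $\Pi_\tau$ is nonzero at $(\xi,\sigma)$, then the hyperplane $\{\zeta:2\zeta\cdot\xi=\sigma\}$ crosses $\tau$. By Plancherel and Cauchy--Schwarz, the second inequality thus gains a factor $\mu$ at $r=2$. By interpolation it gains $\mu^c$ at $r=1+s$. Interpolation with change of measure between this and the first inequality gives
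\[
\int\Big|\sum\Pi_\tau h_\tau\Big|^{1+s}v^{-s}\lesssim\mu^{c(1-\vartheta)}\sum\int|h_\tau|^{1+s}v_\tau^{-s}.
\]
Taking $h_\tau=g_\tau$ proves \eqref{eq:HL}.
\end{proof}

\begin{lem}\label{lem:cut}
There is $r_0=r_0(d)$ with the following property. Given an absolutely continuous probability measure $\pi$ on a cube $\tau$, there is a union $Z$ of at most $r_0$ hyperplanes, containing the faces of $\tau$, such that for every hyperplane $H'$ the union of the cubes $\theta$ crossed by $H'$ with $\dist(\theta,Z)\ge K_0\ell_\theta$ has measure at most $1/2$.
\end{lem}
\begin{proof}
Let $H$ be the hyperplane through $d$ independent samples of $\pi$. Put $\epsilon_0=4^{-d-1}/(d+1)$, and let $y(\xi)$ be the least $y$ with $\mathbb P(\dist(\xi,H)\le y)\ge\epsilon_0$. Take $r$ independent copies of $H$, where $(1-\epsilon_0)^r\le1/4$, and add the faces of $\tau$. For some outcome, their union $Z$ satisfies $\pi\{\xi:\dist(\xi,Z)>y(\xi)\}\le1/4$.

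Given $H'$, let $S=\{\xi:\dist(\xi,H')<y(\xi)/(d+1)\}$. Take samples $\zeta_0,\dots,\zeta_d$, and let $h_i$ be the distance from $\zeta_i$ to the hyperplane through the others. Expanding the signed distance to $H'$ in barycentric coordinates and taking gradients gives
\[
1\le\sum_i\dist(\zeta_i,H')/h_i.
\]
So if all $\zeta_i$ lie in $S$, then $h_i<y(\zeta_i)$ for some $i$. Hence $\pi(S)^{d+1}\le(d+1)\epsilon_0$, that is, $\pi(S)\le1/4$.

Every point $\xi$ of a cube in the statement has $\dist(\xi,H')<\dist(\xi,Z)/(d+1)$. Thus either $\xi\in S$ or $\dist(\xi,Z)>y(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec}, given Proposition \ref{prop:tree}]
By splitting and rescaling, it suffices to consider families in $[0,1]^d$. Let $A<\infty$ be the supremum of $D(\Theta)$ over such families with a common side $\delta\ge\delta_*$, where $\delta_*>0$ is fixed.

Given $\Theta$, spread each mass uniformly over its cube. Grow a tree from $[0,1]^d$ by applying Lemma \ref{lem:cut} at each node, stopping at depth $N$ or at side $\delta$. Its family $\cT$ of leaves satisfies the hypothesis of Lemma \ref{lem:HL} with $\ell=1$ and $\mu=2^{-N}$. Proposition \ref{prop:tree} gives $D_1\le e^{o(N)}$, and rescaling gives $D_2\le A$. Hence
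\[
A\le e^{o(N)}(1+2^{-cN}A)^\beta A^{1-\beta}.
\]
For a large fixed $N$ this yields $A\le A/2+CA^{1-\beta}$. So $A$ is bounded independently of $\delta_*$.
\end{proof}

\subsection{Extremal trees}
Suppose that Proposition \ref{prop:tree} fails. By convexity, there is $s<2/d$ at which $\eta$ is positive and differentiable. Fix this $s$ and write
\[
\eta=\eta(s)>0,\qquad\eta'=\eta'(s),\qquad\kappa=s\eta'-\eta.
\]
An \emph{extremal tree} means a sequence of trees of heights $N\to\infty$ with $D\ge e^{\eta N-o(N)}$. One exists by the definition of $\eta$. We pass to subsequences freely, and after each modification we call the new height $N$. Depths are understood up to $o(N)$. We use three operations.

\begin{enumerate}
\item[(E1)] If the leaves are split into $e^{o(N)}$ classes, some class forms an extremal tree and carries a fraction $e^{-o(N)}$ of the mass. This follows from \eqref{eq:split} and \eqref{eq:upper}. In particular, we always arrange that all leaves have the same depth, and likewise all cubes of any level under consideration.
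\item[(E2)] If a level has depth $N_1$, then the upper tree and one of the lower trees are extremal, provided their respective heights $N_1$ and $N-N_1$ are $\gtrsim N$. This follows from \eqref{eq:comp} and \eqref{eq:upper}.
\item[(E3)] If a level has depth $N_1\gtrsim N$, we may assume that each of its cubes has mass at most $e^{-cN}a$. If it is uniform, we may assume the same for the total mass of its cubes crossed by any one hyperplane.
\end{enumerate}
To justify (E3), remove offending cubes, or offending sets of crossed cubes, one at a time. This takes at most $e^{cN}$ steps. By \eqref{eq:split}, \eqref{eq:comp} and Lemma \ref{lem:flat}, the removed leaves have $D\le e^{pcN+\eta(N-N_1)+o(N)}$. For small $c$ they are not extremal, so (E1) selects the remaining leaves. In (E3), $c$ may depend on the sequence.

\begin{lem}\label{lem:normal}
Consider an extremal tree with $a=1$ whose leaves are separated or have equal side. Let $\cT$ be a level of depth $N_1$, put $N_2=N-N_1$, and assume $N_1,N_2\gtrsim N$. Then there are $\theta$-weights $w_\theta$, functions $f_\theta$ with spectrum in $\Box_4(\theta)$ such that
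\begin{equation}\label{eq:restr}
|f_\theta|^2\le w_\theta\le a_\theta,
\end{equation}
and numbers $\lambda>0$, $0<\mu\le1$ with the following properties. For $\tau\in\cT$ put
\[
E_\tau=\{|f_\tau|^2\sim\lambda a_\tau,\ w_\tau\sim\mu a_\tau\},\qquad\tilde w_\tau=\min(a_\tau,w_\tau/\mu),\qquad\tilde w=\sum\tilde w_\tau,
\]
\[
\cE=\sum a_\tau|E_\tau|,\qquad Y=\lambda\mu^{-\vartheta},\qquad R=\lambda\cE\Big/\sum\|f_\theta\|_2^2.
\]
Then
\begin{equation}\label{eq:lower}
\int\Big|\lambda^{-1/2}\sum_\tau P_\tau(\one_{E_\tau}f_\tau)\Big|^p\tilde w^{-\gamma}\ge e^{\eta N_1-o(N)}\cE>0,
\end{equation}
\begin{equation}\label{eq:rates}
Y=e^{\eta'N_2+o(N)},\qquad R=e^{-\kappa N_2+o(N)},\qquad\kappa\ge0.
\end{equation}
\end{lem}
\begin{proof}
Let $K$ be the best constant in $\int|f|^pw^{-\gamma}\le K\sum\|f_\theta\|_2^2$ under \eqref{eq:restr}. By \eqref{eq:triv}, the same inequality holds with constant $C^N$ for every $(p_1,\gamma_1)$ near $(p,\gamma)$. We first show that $K\ge e^{\eta N-o(N)}$.

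Give $\Theta\times\R^{d+1}$ the measure $a_\theta\,dz$, where $\Theta$ is the set of leaves. Put $Th=\sum a_\theta^{1/2}P_\theta h_\theta$, and take arbitrary $\theta$-weights. Suppose that $|h|\le1$ is supported in a set of measure at most $2^k$ on which $w_\theta\sim2^ja_\theta$. Suppose that $|g|\le1$ is supported in a set of measure at most $2^{k'}$ on which $w\sim2^{j'}$. The summands of $Th$ satisfy \eqref{eq:restr}, up to a constant, with the weights $\min(a_\theta,2^{-j}w_\theta)$. Using $(p,\gamma)$ and four nearby pairs, we get
\[
|\langle Th,g\rangle|\lesssim\min\big(K^{1/p},\,C^N2^{-c|j-j'|-c|k-k'|}\big)\,2^{(j'-j)\gamma/p+k/p+k'/p'}.
\]
Any $h\in L^p$ is a sum $\sum_kc_k2^{-k/p}h_k$, where $|h_k|\le1$ has support of measure at most $2^k$ and $\|c_k\|_{\ell^p}\lesssim\|h\|_p$; see \cite[Lemma 5.1]{KT}. Decompose general $h$ and $g$ in this way for each $j$ and $j'$. Young's inequality on $\mathbb Z^2$ then gives $D^{1/p}\lesssim N^2K^{1/p}+1$, as required.

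Choose $f_\theta,w_\theta$ that nearly attain $K$, and let $S=\sum\|f_\theta\|_2^2$. Since $f_\tau=P_\tau f_\tau$, the function $f$ is the sum over dyadic $\lambda$ and $\mu\le1$ of $f^{\lambda,\mu}=\sum P_\tau(\one_{E_\tau}f_\tau)$. By \eqref{eq:upper} for the upper tree,
\[
\int|f^{\lambda,\mu}|^pw^{-\gamma}\le e^{\eta N_1+o(N)}RY^sS.
\]
By \eqref{eq:triv} for the lower trees, $R\lambda^{s_1}\mu^{-\gamma_1}\le C^N$ for $(s_1,\gamma_1)$ near $(s,\gamma)$. So $RY^s\le C^N\min(\lambda,\lambda^{-1})^c\mu^c$, and all but $O(N^2)$ pairs $(\lambda,\mu)$ are negligible. For one pair, therefore,
\[
\int|f^{\lambda,\mu}|^pw^{-\gamma}\ge e^{\eta N-o(N)}S,\qquad\text{and hence}\qquad RY^s\ge e^{\eta N_2-o(N)}.
\]
On the other hand, \eqref{eq:upper} for the lower trees gives $RY^{s_1}\le e^{\eta(s_1)N_2+o(N)}$ for each $s_1$ near $s$. Letting $s_1\to s$ from both sides gives the formulas in \eqref{eq:rates}. Orthogonality gives $R\lesssim1$, so $\kappa\ge0$. Finally, \eqref{eq:lower} follows from $\tilde w\le w/\mu$ and $\lambda^{-1-s}\mu^\gamma S=\cE/(RY^s)$.
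\end{proof}

\subsection{The bilinear step}
We need local orthogonality for cubes of different sides.

\begin{lem}\label{lem:L2}
Let $\Theta$ be separated, let $f_\theta$ have spectrum in $\Box_4(\theta)$, and let $|f_\theta|^2\le w_\theta$. For every $t$, every $\nu>0$ and every spatial cube $B$ of side at least $\max_\theta\ell_\theta^{-1}$,
\[
\int_{B\cap\{w\le\nu\}}|f|^2\,dx\lesssim\nu|B|.
\]
\end{lem}
\begin{proof}
Let $\ell_1<\ell_2<\cdots$ be the sides that occur. Let $w_j$ be the sum of the weights of side $\ell_j$, and $S_j$ the sum of the $f_\theta$ of side at most $\ell_j$. Choose $F_0\ge\one_B$ with spectrum in $\{|\xi|\le\ell_1\}$ and $\int F_0\lesssim|B|$. Let $\phi_j\ge0$ be a rescaled Schwartz function with integral one and spectrum in $\{|\xi|\le\ell_j\}$. Put
\[
\chi_j=\phi_j*\frac\nu{\nu+w_j},\qquad F_j=\chi_jF_{j-1}.
\]
As $w_j$ is moderate, $w_j\chi_j\lesssim\nu(1-\chi_j)$. Jensen's inequality gives $\chi_j\ge e^{-Cw_j/\nu}$, so $F_j\gtrsim1$ on $B\cap\{w\le\nu\}$.

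The spectrum of $F_j$ lies in $\{|\xi|\le3\ell_j\}$. By separation, all cross terms involving a cube of side $\ell_j$ vanish in $\int|S_j|^2F_j$. Hence
\[
\int|S_j|^2F_j\le\int|S_{j-1}|^2F_j+\int w_jF_j\le\int|S_{j-1}|^2F_{j-1}+C\nu\int(F_{j-1}-F_j).
\]
Sum in $j$.
\end{proof}

\begin{prop}\label{prop:bil}
There is $\eps>0$ for which the following is impossible. An extremal tree has a level $\cT$ of depth $N_1$, with $N_1\gtrsim N$ and $N_2=N-N_1\gtrsim N$. This level is partitioned into groups of mass at most $e^{-c_0N}a$, for some $c_0>0$. Moreover, one of the following holds.
\begin{enumerate}
\item[(I)] $N_1\le\eps N_2$ and the leaves are separated. Any two cubes in different groups can be labeled $\tau,\tau'$ so that every leaf in $\tau$ has side at least $\ell_{\tau'}$.
\item[(II)] $N_1\le\eps N_2$, all leaves have side $\delta$, and cubes in different groups satisfy
\begin{equation}\label{eq:trans}
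\max(\ell_\tau,\ell_{\tau'})^2\le\delta|\xi_\tau-\xi_{\tau'}|.
\end{equation}
\item[(III)] The root is $[0,1]^d$, all leaves have side $\delta$, and \eqref{eq:trans} holds. The level $\cT$ is uniform of side $\ell^2<\delta^{1/2}$. The level of side $\delta^{1/2}$ has depth at least $N_1-\eps N_2$. The level of side $\ell$ has depth $N_1-N_0$, where $N_0\le(\frac12+\eps)N_2$.
\end{enumerate}
\end{prop}
\begin{proof}
Normalize $a=1$ and apply Lemma \ref{lem:normal}. By merging groups, we may assume that there are $O(L)$ groups, each of mass $O(1/L)$, where $L=e^{c_1N}$ and $c_1>0$ is as small as we wish. Below, $c$ and $C$ do not depend on $\eps$ or $c_1$. Put
\[
\frac1{s'}=\frac1s-\frac12,\qquad\nu=e^{-\sqrt\eps N_2},\qquad G=Y^{-1}(\nu^4R)^{-1/s'}.
\]
The hypothesis $s<2/d$ says exactly that $1/s'>(d-1)/2$, so Lemma \ref{lem:flat} applies at $s'$. By \eqref{eq:rates} and $\eta'=(\kappa+\eta)/s$,
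\begin{equation}\label{eq:G}
G=\nu^{-4/s'}\exp\big(-(\tfrac\kappa2+\tfrac\eta s)N_2+o(N)\big).
\end{equation}

\emph{Step 1: pairs of cubes.} Order each pair of cubes from different groups as $(\tau,\tau')$, using the given labeling in case (I). We claim that there are partitions $E_\tau=E^g_{\tau\tau'}\cup E^b_{\tau\tau'}$ such that
\begin{equation}\label{eq:pair}
\int(\one_{E^g_{\tau\tau'}}*\omega_\tau)(\one_{E_{\tau'}}*\omega_{\tau'})\lesssim G|E_{\tau'}|,\qquad
\sum_{(\tau,\tau')}a_\tau a_{\tau'}|E^b_{\tau\tau'}|\lesssim\nu^4\cE.
\end{equation}
The first integral equals $\int_{E^g_{\tau\tau'}}\Xi$, where $\Xi=\one_{E_{\tau'}}*\omega_{\tau'}*\omega_\tau$. This function has integral $|E_{\tau'}|$. Unless it vanishes, it is both a $\tau$-weight and a $\tau'$-weight.

In case (I), Lemma \ref{lem:L2} shows that $E_\tau$ has density $O(\mu/\lambda)$ in every spatial cube of side $1/\ell_{\tau'}$. On such a cube $\Xi$ varies by a bounded factor. Since $\mu/\lambda\le1/Y\lesssim G$, we can take $E^b_{\tau\tau'}=\emptyset$.

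In cases (II) and (III), let $\mathbf e$ be the direction of $\xi_\tau-\xi_{\tau'}$. We have
\[
(2t(\xi_\tau-\xi_{\tau'}),0)=(2t\xi_\tau,t)-(2t\xi_{\tau'},t).
\]
So by \eqref{eq:trans}, $\Xi$ varies by a bounded factor on spatial segments of direction $\mathbf e$ and length $1/\delta$. Tile $\R^{d+1}$ by such segments. Let $E^b_{\tau\tau'}$ be the part of $E_\tau$ lying in segments where $E_\tau$ has density greater than $G$. The first bound in \eqref{eq:pair} follows.

For the second, group the leaves in $\tau$ into slabs $S$ according to $\lfloor\xi_\theta\cdot\mathbf e/\delta\rfloor$. The cubes of a slab are crossed by one hyperplane. By \eqref{eq:holder}, Lemma \ref{lem:flat} and \eqref{eq:restr},
\[
\int\Big(\sum_S|f_S|^2\Big)^{1+s'}v_\tau^{-s'}\le\sum_S\int|f_S|^{2+2s'}v_S^{-s'}\lesssim\sum_{\theta\subset\tau}\|f_\theta\|_2^2.
\]
On lines of direction $\mathbf e$, the $f_S$ are almost orthogonal at scale $1/\delta$, and $v_\tau$ is moderate for $\delta|x|$. So the same bound holds with $\sum_S|f_S|^2$ replaced by the average of $|f_\tau|^2$ over the segment containing $z$.

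Consider a segment where $E_\tau$ has density $y>G$. There this average is $\gtrsim y\lambda a_\tau$, and $v_\tau\sim\lambda a_\tau/Y$. Hence
\[
(GY)^{s'}\lambda a_\tau|E^b_{\tau\tau'}|\lesssim\sum_{\theta\subset\tau}\|f_\theta\|_2^2.
\]
Multiply by $a_{\tau'}$ and sum. Since $(GY)^{-s'}=\nu^4R$, this proves \eqref{eq:pair}.

\emph{Step 2: pruning.} Let $E'_\tau$ be the subset of $E_\tau$ where $\sum_{\tau'}a_{\tau'}\one_{E^b_{\tau\tau'}}\le\nu^3$. Then $\sum a_\tau|E_\tau\setminus E'_\tau|\lesssim\nu\cE$. Put
\[
F_\tau=\lambda^{-1/2}P_\tau(\one_{E'_\tau}f_\tau),\qquad g_\tau=\min(\tilde w_\tau,\ a_\tau\one_{E'_\tau}*\omega_\tau),
\]
omitting those $\tau$ with $|E'_\tau|=0$. We have
\begin{equation}\label{eq:F}
|F_\tau|^2\lesssim g_\tau\le\tilde w_\tau\le a_\tau,\qquad\sum\|F_\tau\|_2^2\lesssim\cE.
\end{equation}
So the right side of \eqref{eq:D} for the $F_\tau$ is $O(D\cE)$, at any exponent and with any of the weights $g_\tau$, $\tilde w_\tau$, $a_\tau$.

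Write $\mathcal A$ for any quantity of the form $e^{\eta N_1+o(N)}\cE$. By \eqref{eq:upper}, the sets $E_\tau\setminus E'_\tau$ contribute at most $\nu\mathcal A$ to \eqref{eq:lower}. Thus $F=\sum F_\tau$ still satisfies
\begin{equation}\label{eq:lower2}
\int|F|^p\tilde w^{-\gamma}\ge e^{\eta N_1-o(N)}\cE.
\end{equation}
Let $F_l$ and $g_l$ be the sums over the $l$-th group, and put
\[
B=\sum_{(\tau,\tau')}a_\tau a_{\tau'}(\one_{E^g_{\tau\tau'}}*\omega_\tau)(\one_{E_{\tau'}}*\omega_{\tau'}).
\]
By \eqref{eq:pair} and the definition of $E'_\tau$,
\begin{equation}\label{eq:B}
B\le1,\qquad\int B\lesssim G\cE,\qquad\sum_{l<l'}g_lg_{l'}\le B+\nu^3.
\end{equation}

\emph{Step 3: the narrow term.} Let $l(z)$ be an index that maximizes $g_l(z)$. Each group has mass $O(1/L)$, so \eqref{eq:upper} gives
\[
\int|F_{l(z)}|^p\tilde w^{-\gamma}\le\sum_l\int|F_l|^p\tilde w^{-\gamma}\le L^{\gamma-s}\mathcal A.
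\]

\emph{Step 4: the broad terms.} Fix $l$. We split $\{z:l(z)\ne l\}$ into three regions, and estimate $\int|F_l|^p\tilde w^{-\gamma}$ on each.

(a) \emph{The region $\tilde w\le\nu^{1/2}$.} Fix $\gamma<\gamma_1<s$. We claim that
\[
\int|F_l|^p\tilde w^{-\gamma_1}\le C^{\eps N_2}\mathcal A.
\]
In cases (I) and (II) this follows from \eqref{eq:triv}. In case (III), the $\tilde w_\tau$ are moderate for $\delta|z|$. Apply Lemma \ref{lem:loc} at the level of side $\delta^{1/2}$, with $\Xi=\tilde w^{-\gamma_1}$ and $b_\rho^s=(\tilde w_\rho/\tilde w)^{\gamma_1}a_\rho^{s-\gamma_1}$. Then use \eqref{eq:triv} between that level and $\cT$. This proves the claim, so the region contributes at most $\nu^cC^{\eps N_2}\mathcal A$.

(b) \emph{The region $\tilde w>\nu^{1/2}$, $g_l\le\nu$.} Here $\tilde w^{-\gamma}\le\nu^{\gamma/2}g_l^{-\gamma}$. By \eqref{eq:upper} with the weights $g_\tau$, the contribution is at most $\nu^{\gamma/2}\mathcal A$.

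(c) \emph{The region $\tilde w>\nu^{1/2}$, $g_l>\nu$.} Here $g_lg_{l(z)}>\nu^2$, so $B\ge\nu^2/2$ by \eqref{eq:B}. The contribution is $\lesssim\nu^{-C}\int|F_l|^pB$. By differentiability, we can fix $s_1>s$, close to $s$, such that
\[
s\,\eta(s_1)-s_1\eta\le(s_1-s)(\kappa+\eta/s).
\]
In cases (I) and (II), \eqref{eq:triv} gives $\int|F_l|^{2+2s_1}\le C^{\eps N_2+o(N)}\cE$. By H\"older's inequality and \eqref{eq:B}, $\int|F_l|^pB\le G^cC^{\eps N_2}\mathcal A$.

In case (III), $B$ is moderate for $\ell^2|z|$. Let $F_{l,\rho}$ be the part of $F_l$ coming from a cube $\rho$ of side $\ell$. Local orthogonality and \eqref{eq:F} give $\sum_\rho\int|F_{l,\rho}|^2B\lesssim\int B\lesssim G\cE$. Now use Lemma \ref{lem:loc} with $b_\rho=a_\rho$, H\"older's inequality, and \eqref{eq:upper} at $s_1$:
\begin{align*}
\int|F_l|^pB
&\le e^{\eta(N_1-N_0)+o(N)}\sum_\rho a_\rho^{-s}\int|F_{l,\rho}|^pB\\
&\le e^{\eta(N_1-N_0)+o(N)}(G\cE)^{1-s/s_1}\Big(\sum_\rho a_\rho^{-s_1}\int|F_{l,\rho}|^{2+2s_1}\Big)^{s/s_1}\\
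&\le e^{\eta(N_1-N_0)+o(N)}(G\cE)^{1-s/s_1}\big(e^{\eta(s_1)N_0}\cE\big)^{s/s_1}\\
&\le\big(Ge^{(\kappa+\eta/s)N_0}\big)^{1-s/s_1}\mathcal A.
\end{align*}
Insert \eqref{eq:G} and $N_0\le(\frac12+\eps)N_2$. The terms $\pm\kappa N_2/2$ cancel, and a gain $e^{-\eta N_2/(2s)}$ remains inside the bracket. In all three cases, region (c) thus contributes at most $\nu^{-C}C^{\eps N_2}e^{-cN_2}\mathcal A$.

Comparing Steps 3 and 4 with \eqref{eq:lower2}, we find
\[
e^{-o(N)}\le L^{\gamma-s}+L^pC^{\eps N_2}\big(\nu^c+\nu^{-C}e^{-cN_2}\big).
\]
Recall that $\nu=e^{-\sqrt\eps N_2}$. If first $\eps$ and then $c_1$ are small, the right side decays exponentially in $N$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tree}}
Fix $\eps<1$ as in Proposition \ref{prop:bil}. We show that every extremal tree contains a configuration ruled out by that proposition or by Lemma \ref{lem:HL}.

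\subsubsection{Finding a uniform level}
We claim that, after removing leaves, any extremal tree has a uniform level of depth between $\eps N/4$ and $N/2$.

Let $i=\lfloor\eps N/4\rfloor$ and $i'=\lfloor N/2\rfloor$. By (E1), we may assume that generation $i'$ is separated. For each leaf, let $\ell\ge\ell'$ be the sides of its ancestors in generations $i$ and $i'$. Fix $c_0>0$. By taking quantiles, choose $O(e^{c_0N})$ dyadic numbers such that the leaves with $\ell$ in any one complementary open interval have mass at most $e^{-c_0N}a$.

Consider the leaves for which $[\ell',\ell]$ contains none of the chosen numbers. Suppose that (E1) selects this class. Take its upper tree at generation $i'$, and group generation $i$ by the complementary intervals. This is configuration (I), which is impossible.

So the other leaves form an extremal tree. Sort them by a chosen number in $[\ell',\ell]$. By \eqref{eq:split}, one class has $D\ge e^{(\eta-pc_0)N-o(N)}$, and the chosen number is the side of a uniform level for this class. Letting $c_0\to0$ slowly proves the claim.

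Apply the claim and pass to the upper tree, so that all leaves have the same side. Then apply it again, to get a uniform level of side $\ell_*$ and depth $N_*$, with $N_*\gtrsim N$ and $N-N_*\gtrsim N$.

Put $b=\lfloor N_*/2\rfloor$. On the way to a given leaf, let $\rho$ be the node of generation $b$, and let $\tau$ be the first node with $\ell_\tau^2\le\ell_\rho\ell_*$. By (E1), we may assume that the generation $b'$ of $\tau$ does not depend on the leaf.

\subsubsection{Case 1: $b'-b=o(N)$}
Pass to the upper tree at side $\ell_*$, and then to an extremal lower tree rooted in generation $b-\lfloor\eps b/2\rfloor$. Let $\cT$ consist of the nodes $\tau$, grouped by their ancestors $\rho$. By (E1) and (E3), we may assume that the $\rho$ are separated and have exponentially small relative mass. Separation gives \eqref{eq:trans} with $\delta=\ell_*$. This is configuration (II), which is impossible.

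\medskip
From now on $b'-b\gtrsim N$. Pass to an extremal lower tree rooted in generation $b$, and rescale its root to $[0,1]^d$. The uniform level now has side $2^{-J}$, where $J\to\infty$.

By (E1) and a diagonal argument over rational $t$, there is a nondecreasing function $h$ on $(0,1)$ with the following property. If $h$ is continuous at $t$ and $k=tJ+O(1)$, then all cubes of the level of side $2^{-k}$ have depth $h(t)N+o(N)$. Since $b'-b\gtrsim N$, and since $\gtrsim N$ generations lie below the uniform level, we have $0<h<1$ on $(\frac12,1)$.

\subsubsection{Case 2: $h$ is constant on a subinterval of $(\frac12,1)$}
Let $h_0$ be this constant, and let $(y,y')$ be the interior of $\{h=h_0\}$. If $y=0$, put $x=0$ and $h(0)=0$. Otherwise choose a continuity point $x<y$ close to $y$. In either case $h(x)<h_0$, and there is $r$ with $y<x+r<x+2r<y'$.

Pass to an extremal lower tree rooted at side $2^{-\lfloor xJ\rfloor}$, and rescale. With $\ell=2^{-\lfloor rJ\rfloor}$, the levels $\cR$ and $\cT$ of sides $\ell$ and $\ell^2$ have the same depth $N_1$, up to $o(N)$. Both $N_1$ and $N_2=N-N_1$ are $\gtrsim N$. By (E3), Lemma \ref{lem:HL} applies with $\mu=e^{-cN}$, and \eqref{eq:triv} gives $D_1\le e^{o(N)}$. Hence
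\[
D\le e^{\eta N+o(N)}\big(e^{-\eta N_2}+e^{-cN}\big)^\beta,
\]
which contradicts extremality.

\subsubsection{Case 3: $h$ is strictly increasing on $(\frac12,1)$}
By Lebesgue's theorem, $h$ has a finite derivative at some $x\in(\frac12,1)$. The function $\phi(r)=h(x+2r)-h(x+r)$ is positive, and is $O(r)$ as $r\to0$. Choose a small $r_*$ such that all points $x+2^{-i}r_*$ are continuity points of $h$. Some $r=2^{-i}r_*$ with $i\ge2$ satisfies
\[
\phi(r)<(\tfrac12+\eps)\phi(2r),
\]
since otherwise $\phi(2^{-i}r_*)\gtrsim(\frac12+\eps)^i$.

Choose $t>0$ small, such that $x+2t$, $x+2r-t$ and $x+4r-2t$ are also continuity points. Pass to an extremal lower tree rooted at side $2^{-\lfloor xJ\rfloor}$, and rescale. Put
\[
\ell=2^{-\lfloor rJ\rfloor},\qquad\ell_0=2^{-2\lfloor tJ\rfloor},\qquad\delta=\ell^4/\ell_0,
\]
and pass to the upper tree at side $\delta$. Let $\cT$ be the level of side $\ell^2$, grouped by the cubes of side $\ell_0$.

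The level of side $\ell_0$ has depth $\gtrsim N$, because $h(x+2t)>h(x)$. By (E1) and (E3), we may assume that its cubes are separated and have exponentially small relative mass. Separation gives \eqref{eq:trans}. For small $t$, the two depth conditions in (III) follow from the choice of $r$ and the continuity of $h$ at $x+2r$ and $x+4r$. This is configuration (III), which is impossible.

Each case is contradictory. This proves Proposition \ref{prop:tree}, and with it Theorems \ref{thm:dec} and \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:nls}}\label{s:nls}
The argument is the standard one, as in \cite{TT}. Let $p=2+4/d$, and let $I\ni0$ be an interval of length at most one. Since $p'<p$, Theorem \ref{thm:main}, duality and the Christ--Kiselev lemma \cite{CK} give
\[
\Big\|\int_0^te^{i(t-t')\Delta}F(t')\,dt'\Big\|_{C(I;L^2)\cap L^p(X\times I)}\lesssim\|F\|_{L^{p'}(X\times I)}.
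\]
The nonlinearity $\mathcal N(u)=\pm|u|^{p-2}u$ satisfies
\[
\|\mathcal N(u)-\mathcal N(u')\|_{p'}\lesssim(\|u\|_p+\|u'\|_p)^{p-2}\|u-u'\|_p.
\]
So there is $\epsilon_0>0$ such that the Duhamel map is a contraction on the ball of radius $2\epsilon_0$ in $L^p(X\times I)$ whenever $\|e^{it\Delta}f\|_{L^p(X\times I)}\le\epsilon_0$. Given $f$, this condition holds on a short interval for all data near $f$. We obtain existence and Lipschitz dependence on the data. Uniqueness follows from the same estimates on short subintervals.

If $iu_t+\Delta u=F\in L^{p'}$, then by density
\[
\|u(t)\|_2^2-\|f\|_2^2=2\operatorname{Im}\int_0^t\int_XF\bar u.
\]
The right side vanishes for $F=\mathcal N(u)$, so mass is conserved. If $C_X\|f\|_2\le\epsilon_0$, we can take $|I|=1$ and iterate, and the solution is global. \qed

\appendix
\section{On sharpness of estimate \eqref{eq:main}}\label{app}
The two examples below are the analogues of those in \cite{BCP}.

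Let $\hat f=\one_{|\xi|\le L}$ with $L$ large. Then $|e^{it\Delta}f|\gtrsim L^{d/2}\|f\|_2$ for $|x|\le c/L$ and $|t|\le c/L^2$. A lossless $L^p$ estimate therefore requires $\frac d2\le\frac{d+2}p$, that is, $p\le2(d+2)/d$.

Next, let $f$ be independent of the periodic variables, with $\hat f=\one_{|\xi|\le1/L}$ on $\R^m$. Then $|e^{it\Delta}f|\gtrsim L^{-m/2}\|f\|_2$ for $|(x_1,\dots,x_m)|\le cL$ and $|t|\le cL^2$. This requires $\frac2q+\frac mp\le\frac m2$, which at $p=2(d+2)/d$ means $q\ge2(d+2)/m$.

Finally, with no Euclidean direction even the estimate on a unit time interval can fail. See \cite{B} for $\T$ and \cite{TT} for $\T^2$.

\end{document}
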